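\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\eps{\varepsilon}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\T{\mathcal{T}}
\def\E{\mathbb{E}}
\newcommand{\step}[2]{\vskip5mm\noindent\emph{Step #1:} #2\par\nobreak\smallskip}

\begin{document}

\title{Universal Cycles for Subsets over an Alphabet of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A universal cycle for the $k$-subsets of an $n$-set is a cyclic word in
which every $k$-subset appears exactly once as $k$ consecutive letters.
One can exist only if $n$ divides $\binom nk$. We show that this
condition is sufficient whenever $n\geq Ck$, where $C$ is an absolute
constant. This is best possible apart from the value of $C$. Sufficiency
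for large $n$ was conjectured by Chung, Diaconis and Graham, and was
previously known only for $n$ beyond an unspecified function of $k$.
\end{abstract}

\section{Introduction}

A \emph{universal cycle} (or \emph{ucycle}) for a family of combinatorial
objects is a cyclic word whose intervals of a given length represent every
object exactly once. Chung, Diaconis and Graham \cite{CDG} introduced
ucycles as a generalization of de Bruijn cycles and made conjectures about
them for permutations and for subsets. In both cases the question is how
large the alphabet has to be. For permutations of length $n$, Johnson
\cite{Jo} showed that $n+1$ letters are enough, which is optimal. Our
subject is the corresponding question for subsets.

A ucycle for the $k$-subsets of $[n]=\{1,2,\dots,n\}$ is a cyclic word of
length $\binom nk$ over $[n]$ in which each $k$-subset is the set of
letters of exactly one interval of length $k$. For instance $1234513524$
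is a ucycle for the $2$-subsets of $[5]$. Each occurrence of a letter lies
in $k$ intervals, so $k$ must divide $\binom{n-1}{k-1}$. Equivalently, $n$
must divide $\binom nk$. The conjecture in \cite{CDG} was that for every
$k$ there is an $n_0(k)$ such that this condition is sufficient for
$n\geq n_0(k)$.

Jackson \cite{Ja} proved this for $k=3$, and Hurlbert \cite{H} dealt with
$k\in\{3,4,6\}$ when $n$ and $k$ are coprime. The conjecture was proved for
all $k$ by Glock, Joos, K\"uhn and Osthus \cite{GJKO}. Their argument rests
on the general existence theorem for hypergraph designs and gives no
explicit $n_0(k)$. It also begins with a walk through every ordered
$(k-1)$-tuple, for which there is room only if $n\geq k!$. When $k$ is
allowed to be large compared with $\log n$, the general results that we know
of are approximate. Following work of Curtis, Hines, Hurlbert and Moyer
\cite{CHHM} and Blackburn \cite{B} for fixed $k$, D\k{e}bski and Lonc
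\cite{DL} showed that if $k=o(n)$ then some cyclic word contains
$(1-o(1))\binom nk$ of the subsets with no repetition.

Our main result is that $n_0(k)$ can be taken to be linear in $k$.

\begin{theorem}
There is an absolute constant $C$ such that, for all $k\geq1$ and
$n\geq Ck$, a ucycle for the $k$-subsets of $[n]$ exists if and only if $n$
divides $\binom nk$.
\end{theorem}

No bound of smaller order is possible. Indeed, for odd $k\geq3$ the
divisibility condition holds when $n=k+2$, but Stevens et al.\ \cite{S}
showed that there is no ucycle.

The next section contains the construction. In the final section we drop
the divisibility condition and, for large $k$ and $n\geq Ck$, find the
exact lengths of the best packings and coverings.

As in \cite{Jo}, we start from a supply of short cycles and join them up.
Our short cycles come from the code of Graham and Sloane \cite{GS}. The
plan of setting aside an algebraic structure, covering nearly everything
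else at random, and correcting the error first with signs and then by local
exchanges is due to Keevash \cite{K}. The random covering descends from
R\"odl's method \cite{R}, and random walks on the ordered edges of a
hypergraph have been used in \cite{GGJKO,GJKO,JK}. The new difficulty is
that the error must be corrected at a cost per set which does not grow
with $k$.

The construction uses no design theory and works for all $k$ above an
absolute constant. The finitely many smaller values of $k$ are covered by
\cite{GJKO}, on increasing $C$.

\section{A Construction for Subsets}

We assume that $k$ and $n/k$ both exceed a large absolute constant. All
implied constants are absolute and do not depend on this one. Put
\[
\eps=\sqrt{k/n},\qquad N=\binom nk,\qquad M=\frac1n\binom n{k+1},
\qquad s=20.
\]
Thus $\eps$ is small, $M=\Theta(N/k)$ and $M\geq n^{100}$. We write
\emph{whp} for ``with probability $1-e^{-\Omega(\eps n)}$''. Since
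$\log\binom n{k+1}=O(\eps^2n\log(1/\eps))$, any $n^{O(1)}\binom n{k+1}$
statements which each hold whp also hold simultaneously whp.

The symbol $K$ always denotes a $(k+1)$-subset of $[n]$, and its
$k$-subsets are its \emph{faces}. A $(k-1)$-set is a \emph{ridge}. We write
$V+a$ for $V\cup\{a\}$.

The \emph{transition graph} $D$ has as vertices the $(k-1)$-tuples of
distinct letters and as arcs the $k$-tuples of distinct letters. The arc
$\sigma=x_1\dots x_k$ has tail $x_1\dots x_{k-1}$, head $x_2\dots x_k$ and
\emph{outer letters} $x_1,x_k$. It \emph{lies on} the set
$\pi\sigma=\{x_1,\dots,x_k\}$. Let $\partial\sigma$ be the head minus the
tail, and extend $\pi$ and $\partial$ linearly. By Euler's theorem it is
enough to choose one arc on each $k$-set so that the chosen arcs form a
weakly connected graph and their sum is in the kernel of $\partial$.

Most $k$-sets will be covered by about $M$ disjoint cycles of length $k+1$.
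Each of these cycles can help with one small repair in its neighbourhood.
We will arrange that only $O(\eps M)$ repairs are needed and that they are
evenly spread. The following definitions and lemmas make this precise.

For $0\leq j\leq s$, $m=k-j$ and $0\leq h\leq m$, the \emph{sphere} of
$m$-sets with centre $K$ and radius $h$ is
$\Sigma=\{V:|V|=m,\ |V\setminus K|=h\}$. Its \emph{allowance} is
\[
A(\Sigma)=\frac{M|\Sigma|}{\binom nm}+kn
=\frac1n\binom mh\binom{n-m}{j+h+1}+kn,
\]
where the second expression comes from double counting. We have
\begin{equation}\label{allow}
A(\Sigma)=\Theta(n^j+kn)\ \text{ if }h=0,\qquad
A(\Sigma)=\Omega(kn^{j+\min(h,s)})\ \text{ if }h\geq1.
\end{equation}
When $h\geq1$ the term $kn$ affects $A(\Sigma)$ only by a constant factor.
In all cases $|\Sigma|=O(kA(\Sigma))$. For a multiset, or a non-negatively
weighted family, $X$ of sets with sizes in $[k-s,k]$, let $X(\Sigma)$ be
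its total weight in $\Sigma$ and put
\[
\|X\|=\max_\Sigma X(\Sigma)/A(\Sigma).
\]
We call $X$ \emph{sparse} if $\|X\|=O(\eps)$. A sparse multiset is
\emph{thin} if each occurrence of a ridge $T$ in it can be given a $k$-set
$T^+\supset T$, its \emph{guard}, so that for every $K$ only $O(\eps n)$
occurrences have $T\subset K$ and $T^+\not\subset K$. A union of $O(1)$
thin multisets is thin.

The four \emph{traces} of an arc $\sigma$ are the sets obtained from
$\pi\sigma$ by deleting a subset of the outer letters. A multiset of arcs
is thin if the multiset of its traces is thin. To check this we use sets of
arcs called \emph{tests}, which are of two sorts.
\begin{itemize}
\item A \emph{sphere test} consists of the arcs for which a specified one
of the four traces lies in a given sphere $\Sigma$. Its allowance is
$A(\Sigma)$.
\item A \emph{ridge test} consists of the arcs which have exactly one
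letter outside a given $K$, this being an outer letter. Its allowance is
$n$.
\end{itemize}
A multiset with $O(\eps A(\Gamma))$ arcs in each test $\Gamma$ is thin,
because we can guard the two ridges of $\sigma$ by $\pi\sigma$. If
$\mu(\Gamma)$ is the proportion of all arcs which lie in $\Gamma$, then
$M\mu(\Gamma)\leq A(\Gamma)$. Also,
\begin{equation}\label{short}
\text{a walk of length $O(k)$ has $O(A(\Gamma)/n)$ arcs in any test $\Gamma$.}
\end{equation}
For a sphere test this is trivial. For a ridge test, two arcs whose only
letter outside $K$ is the first must be at least $k$ steps apart, and the
same holds for the last letter.

A random rule is \emph{symmetric} if its distribution is compatible with
all permutations of $[n]$.

\begin{lemma}\label{sym}
Apply a symmetric rule to each member of a weighted family $X$.
\begin{enumerate}
\item[(a)] If the rule produces a set, the expected weight produced in any
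sphere $\Sigma$ is $O(\|X\|A(\Sigma))$.
\item[(b)] If the rule orders a $k$-set uniformly at random, the expected
weight produced in any test $\Gamma$ is $O(\|X\|A(\Gamma))$.
\item[(c)] If the rule produces a walk of length $O(k)$, the expected weight
of arcs produced in any test $\Gamma$ is $O(k\|X\|A(\Gamma))$.
\end{enumerate}
If each application is conditioned on an event of probability at least $q$,
the bounds are multiplied by at most $1/q$.
\end{lemma}

\begin{proof}
We may assume that $X$ consists of $m$-sets. Let the target sphere or test
have centre $K$ and allowance $A$, and let $\Sigma_h$ be the sphere of
$m$-sets with centre $K$ and radius $h$. All members of $\Sigma_h$ make the
same expected contribution $q_h$. The total is therefore at most
\[
O(\|X\|)\sum_h q_h\frac{M|\Sigma_h|}{\binom nm}+\|X\|kn\,q_0.
\]
The sum is $M$ times the expected contribution of a uniformly random
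$m$-set, so by symmetry it is $O(A)$ in (a) and (b), and $O(kA)$ in (c). In
(a) and (b) either $q_0\leq1$ and $A\geq kn$, or the target is a ridge test
and $q_0=0$. In (c) we have $q_0=O(A/n)$ by (\ref{short}). The last
assertion is clear.
\end{proof}

\begin{lemma}\label{conc}
Let $X_1,\dots,X_t\in[0,b]$ be random variables revealed in turn, and let
$\nu$ be the sum of their expectations, each conditional on the past. For
$x>0$, each of the inequalities
\[
\sum X_i\leq2\nu+bx,\qquad \nu\leq2\sum X_i+2bx
\]
fails with probability at most $e^{-x}$.
\end{lemma}

\begin{proof}
On $[0,1]$ we have $e^y\leq1+2y$ and $e^{-y}\leq1-y/2$. Hence
$\exp((\sum X_i-2\nu)/b)$ and $\exp((\nu/2-\sum X_i)/b)$ have expectation at
most $1$. Apply Markov's inequality.
\end{proof}

Usually we take $x=\eps n$. If each of a sequence of random choices
contributes $O(A/n)$ to every sphere or test of allowance $A$, then whp
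every one of the totals is at most $2\nu+O(\eps A)$.

\begin{lemma}\label{perturb}
Let a sparse multiset be divided into bundles of size $O(1)$. Suppose that
the bundles independently produce $O(1)$ sets each, with sizes in
$[k-s,k]$. Suppose that each set produced is obtained from a member of the
bundle by deleting $O(1)$ uniformly random letters and then adding $O(1)$
uniformly random letters, possibly conditioned on an event of probability
$\Omega(1)$, and that at least one letter is deleted or added. Then whp the
sets produced form a thin multiset.
\end{lemma}

\begin{proof}
They are sparse by Lemmas \ref{sym} and \ref{conc}. Fix $K$. A ridge
produced without adding a letter comes from a $k$-set, which we take as its
guard. It counts for $K$ only if this $k$-set has exactly one letter
outside $K$ and that letter is deleted. There are $O(\eps kn)$ candidates,
each with probability $O(1/k)$. Any other ridge arises by adding a random
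letter to a $(k-2)$-set. By Lemma \ref{sym} the expected number of these
$(k-2)$-sets inside $K$ is $O(\eps n^2)$, and the added letter is in $K$
with probability $O(1/n)$. Lemma \ref{conc} with $b=O(1)$ finishes the
proof.
\end{proof}

The next lemma lets us collect the members of a sparse multiset in a very
small number of places while changing only $O(1)$ letters of each.

\begin{lemma}\label{core}
Consider a list of sets $V$ with $k-4\leq|V|\leq k$, in which each ridge
$V$ may carry up to two marks $a\notin V$. Suppose that the sets $V$ and
$V+a$ form a sparse multiset. Then there is a family $\U$ of $(k-s)$-sets
with $\|\U\|=O(n^{-10})$, and for each $V$ a chain
$V=V_0\supset V_1\supset\dots\supset V_p\in\U$ losing one letter at a time,
such that all the sets $V_i$ and $V_i+a$ form a sparse multiset.
\end{lemma}

We call $V_p$ the \emph{core} of $V$.

\begin{proof}
Put each $(k-s)$-set in $\U$ independently with probability
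$\rho=\min(1,n^5k^{4-s})$. A sphere $\Sigma$ of $(k-s)$-sets has
$A(\Sigma)=\Omega(n^sk^{-s-1}|\Sigma|)$ and $A(\Sigma)=\Omega(n^s)$, and
whp it contains at most $2\rho|\Sigma|+n$ members of $\U$. This gives the
bound on $\|\U\|$. Each $V$ has $\Omega(k^{s-4})$ subsets of size $k-s$,
and whp a proportion at least $\rho/4$ of them are in $\U$.

Fix a sphere $\Sigma$ of $(k-j)$-sets with centre $K$, radius $h$ and
allowance $A$. Suppose first that the chains are uniformly random, with no
reference to $\U$. Let $g(U)$ be the expected number of sets $V_i$ and
$V_i+a$ in $\Sigma$ which come from chains ending at $U$. By Lemma
\ref{sym}, $\sum_Ug(U)=O(\eps A)$.

We claim that $g(U)=O(n^4k^{4-s}A)$. The number of members of $\Sigma$
containing $U$ is $O(n^{\min(h,s)})$: it is always at most $n^s$, and if
$h\leq s$ then it is zero unless $|K\setminus U|\leq2s+1$, in which case it
is $O(n^h)$. By (\ref{allow}) this number is $O(An^{-j})$. Each such member
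lies in $O(n^j)$ sets of size at most $k$. By sparseness and (\ref{allow}),
any one set occurs $O(n^4)$ times as $V$ or $V+a$. Finally, a given chain
ends at $U$ with probability $O(k^{4-s})$. This proves the claim.

If $\rho<1$ then $g(U)/\rho=O(A/n)$, so whp
$\sum_{U\in\U}g(U)/\rho=O(\eps A)$. If $\rho=1$ this bound is automatic.
Fix $\U$ with all of these properties and choose the chains independently,
conditioned on ending in $\U$. The expected count in $\Sigma$ is at most
$4\sum_{U\in\U}g(U)/\rho$, and Lemma \ref{conc} applies.
\end{proof}

Our last definition is a way of joining two arcs $\omega$ and $\omega'$.
Choose a uniformly random arc $\beta$. Then choose a uniformly random arc
$\alpha$ sharing no letter with $\omega$ or $\beta$, and a uniformly random
arc $\gamma$ sharing no letter with $\beta$ or $\omega'$. The walk spelled
by $\omega\alpha\beta\gamma\omega'$ is a \emph{link}. Its first half comes
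from $\omega$ by a symmetric rule, and its second half comes from $\omega'$
by a symmetric rule. When we make many independent links we will estimate
the first halves and the second halves separately. For either estimate we
may imagine that each half is drawn at the same time as the arc it comes
from.

\begin{proof}[Proof of Theorem 1:]
Suppose that $k$ divides $\binom{n-1}{k-1}$.

\step{1}{Setting aside short cycles}

A cyclic ordering of $K$ spells a cycle of length $k+1$ in $D$ with one arc
on each face of $K$. We call this a \emph{short cycle} on $K$. For example,
when $k=3$ the ordering $1234$ gives the arcs $123$, $234$, $341$, $412$.
By choosing the ordering we can make the short cycle pass through any given
arc or vertex whose letters are in $K$.

No two $(k+1)$-sets with sum $0$ modulo $n$ have a common face. For any
ridge $T$, all but $O(k)$ of the sets $T+y$ are faces of such sets: the
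remaining letter is determined by $y$, and it need only avoid $T+y$.
Discard each $(k+1)$-set of sum $0$ independently with probability $\eps$.
Let $\K$ be the family that remains, and let $G$ be the family of $k$-sets
which are not faces of members of $\K$. As $k=\eps^2n$, Chernoff's
inequality allows us to fix $\K$ so that
\begin{equation}\label{deg}
\text{every ridge lies in between $\eps n/2$ and $2\eps n$ members of $G$.}
\end{equation}
The orderings of the members of $\K$ will not be chosen until Step 6.

In a sphere $\Sigma$ of $k$-sets with centre $K$ and radius $h\geq1$, each
set can be written in $h$ ways as $T+y$ with $y\notin K$, and each such $T$
has at least $n-2k$ choices of $y$. So $|G\cap\Sigma|=O(\eps|\Sigma|)$.
A sphere of radius $0$ has only $k+1$ members. Hence $\|G\|=O(\eps k)$. The
purpose of the next two steps is to remove this factor of $k$.

\step{2}{Dividing the remaining sets into classes}

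Let $J=\lfloor\log_2k\rfloor$ and $d_j=2^{-j}\eps n$, so that
$1/\eps\leq d_J<2/\eps$ and $2^{-j}k=\eps d_j$. We will partition $G$ into
classes $R_0,\dots,R_J$. For $j<J$, call a ridge \emph{$j$-low} if it lies
in fewer than $d_j/20$ members of $R_{j+1}$, and call a vertex $j$-low if
its set of letters is. We require the following properties.
\begin{enumerate}
\item $\|R_j\|=O(\eps^2d_j)$ for all $j$.
\item If $j<J$ and $d_j\geq n^{0.1}$, then no ridge is $j$-low.
\item If $j<J$ and $d_j<n^{0.1}$, then each ridge lies in at most
$10n^{0.1}$ members of $R_j\cup R_{j+1}$.
\item If $j<J$, then each test $\Gamma$ contains
$O(k!\,\eps A(\Gamma)/d_j)$ arcs which lie on a member of $R_j$ and have a
$j$-low tail.
\end{enumerate}

Give each $k$-set independently the index $j<J$ with probability
$2^{-j-1}$, and the index $J$ otherwise. Let $R_j$ consist of the members
of $G$ with index $j$. By Lemma \ref{conc}, property 1 fails at a given
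sphere $\Sigma$ with probability at most $e^{-\eps A(\Sigma)}$. By
(\ref{deg}), a ridge is expected to lie in at least $d_j/8$ members of
$R_{j+1}$ and at most $2d_j$ members of $R_j\cup R_{j+1}$. So it is $j$-low
with probability $e^{-\Omega(d_j)}$, even given the index of one set, and
it violates property 2 or 3 with probability $e^{-\Omega(n^{0.1})}$.

For property 4 we may assume that $d_j<n^{0.1}$, and so $\eps>n^{-0.1}$.
Fix a test $\Gamma$ with allowance $A$. For each ridge $T$, take the number
of arcs in question whose tail is an ordering of $T$, divide by $k!$, and
truncate at $b=10n^{0.1}/k$. Call the result $F_T$. The truncation has no
effect if property 3 holds. The sum $F=\sum_TF_T$ satisfies
\[
\E F\leq N\mu(\Gamma)2^{-j}e^{-\Omega(d_j)}=O(\eps A/d_j).
\]
Finner's inequality \cite{F} says that if $f_T$ are non-negative functions
of independent variables, and each variable affects at most $k$ of them,
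then $\E\prod f_T\leq\prod(\E f_T^k)^{1/k}$. With $f_T=e^{F_T/(kb)}$ it
gives $\E e^{F/(kb)}\leq e^{2\E F/(kb)}$. So the probability that
$F>2\E F+\eps A/d_j$ is at most $\exp(-An^{-0.3}/10)$.

We avoid all of these bad events using the local lemma \cite{AS}. This
requires numbers $x_B\in(0,1)$ with
$\Pr(B)\leq x_B\prod_{B'}(1-x_{B'})$, where $B'$ runs over the events
sharing a variable with $B$. Let $u$ be the allowance of the sphere or test
to which $B$ refers, or $n$ if it refers to a ridge, and put
$x_B=\exp(-n^{0.05}-u/n)$. We have shown that $\Pr(B)\leq x_B^2$. The event
$B$ is determined by the indices of at most $n^5u$ sets: those in the
sphere, those containing the ridge, or those containing the tail of an arc
of the test. The events fall into at most $n^2$ kinds, each indexed by the
centre or the ridge. By symmetry, one $k$-set is involved in at most $n^6u$
events of a given kind. So the $x_B$ involving one $k$-set sum to at most
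$n^9e^{-n^{0.05}}\leq n^{-7}$. It follows that
$\prod_{B'}(1-x_{B'})\geq e^{-2u/n^2}\geq x_B$, and the partition exists.

\step{3}{Covering most of these sets by one walk}

We will find a closed walk $W$ in $D$ with length congruent to $|G|$
modulo $k$, and divide its arcs into \emph{useful} and \emph{wasted} ones,
so that
\begin{itemize}
\item the useful arcs lie on distinct members of $G$,
\item the members of $G$ with no useful arc form a sparse family,
\item the wasted arcs are thin.
\end{itemize}

We generate walks of length $\ell=n^3$ in phases $j=0,1,\dots,J-1$. Fix a
phase, write $d=d_j$, and say low for $j$-low. A member of $R_j$ is
\emph{active} if it does not yet have a useful arc. Give the $k$-sets
weights
\[
w(S)=\left\{\begin{array}{ll}
1&\text{ if $S$ is active}\\
d^{-0.9}&\text{ if }S\in R_{j+1}\\
d^{-0.5}/n&\text{ otherwise.}
\end{array}\right.
\]
The weights are updated only between walks.

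Suppose that the current arc has first letter $x$ and that its other
letters form the ridge $T$. For $y\notin T$ let
$p_y=w(T+y)/\sum_zw(T+z)$. If $T$ is low, the next letter is $y$ with
probability $p_y$. Otherwise the total weight at $T$ is at least
$d^{0.1}/20$, so every $p_y\leq1/4$. In this case the next letter is never
$x$, and is $y\neq x$ with probability
\[
p_y\,\frac{(1-2p_x)^{-1}+(1-2p_y)^{-1}}{1+\sum_zp_z(1-2p_z)^{-1}}.
\]
This is Durbin's rule for sampling without replacement \cite{Du}. These
numbers sum to $1$ and lie in $[\frac23p_y,2p_y]$. In both cases $p_x$
times the probability of passing from $x$ to $y$ is symmetric in $x$ and
$y$. Hence the measure $w(\pi\sigma)$ on arcs is stationary, and the
stationary walk read backwards obeys the same rule.

In a \emph{trial} we choose a uniformly random arc $\sigma_1$. With
probability $w(\pi\sigma_1)$ we extend it by this rule to a walk
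$\sigma_1,\dots,\sigma_\ell$, and otherwise the trial produces nothing.
For every $t$ and every arc $\sigma$,
\begin{equation}\label{stat}
\Pr(\text{a walk is produced and }\sigma_t=\sigma)=\frac{w(\pi\sigma)}{k!\,N}.
\end{equation}
We \emph{accept} the walk if $|\pi\sigma_t\setminus\pi\sigma_{t'}|>15$
whenever $|t-t'|\geq\sqrt k$, and otherwise we ignore it. An arc of an
accepted walk is useful if its set is in $R_j\cup R_{j+1}$ and has no
earlier useful arc. All other arcs are wasted. The phase consists of
$\lceil\log_2d\rceil$ blocks of $32\lceil N/\ell\rceil$ trials.

We first show that, given any one of its arcs, a walk is accepted with
probability at least $1/2$. Let $t_0=\lfloor\sqrt k/2\rfloor$. We claim
that, from any starting arc and for any $k$-set $S$, the arc reached after
$t_0$ steps has at most $15$ letters outside $S$ with probability
$O(n^{-10})$.

If $d\geq n^{0.1}$ then no ridge is low, so at each step each letter has
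probability $O(n^{-0.01})$. Condition on all but the last $1015$ steps. For
the event to occur, all but at most $1030$ letters of $S$ must be among the
$k-1015$ letters of the final arc already fixed, and at least $1000$ of the
last $1015$ letters must be among the remaining letters of $S$. This has
probability $O(n^{-10})$. If $d<n^{0.1}$ then $k=\eps^2n>n^{0.8}$, and by
property 3 the total weight at each ridge is $O(n^{0.1})$. So each step
chooses a letter outside $S$ with conditional probability
$\Omega(n^{-0.15})$. Since $t_0=\Omega(n^{0.4})$, the claim follows from
Lemma \ref{conc}.

Now condition on $\sigma_t$ and let $t_2-t_1\geq\sqrt k$. If
$t\leq t_2-t_0$, reveal the walk up to time $t_2-t_0$ and apply the claim
with $S=\pi\sigma_{t_1}$. Otherwise $t\geq t_1+t_0$ and we do the same
backwards. There are at most $n^6$ pairs of times, so the walk is accepted
with probability at least $1/2$.

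Accepted walks have two properties that we need. First, the arcs on any one
set are consecutive, and so all but the first have a low tail. This is
because a letter from outside the set, once added, stays for $k$ steps, and
a later return is forbidden. Secondly,
\begin{equation}\label{incr}
\begin{array}{l}
\text{an accepted walk has $O(A/(n\sqrt k))$ arcs in a sphere test}\\
\text{of allowance $A$, and $O(1)$ arcs in a ridge test.}
\end{array}
\end{equation}
For spheres of radius at least $5$ this follows from (\ref{allow}) and
$\ell=n^3$. In any other test each arc has at most $6$ letters outside the
centre, so any two of them differ in at most $13$ letters. They therefore
occur within $\sqrt k$ consecutive steps, and we use $A\geq kn$ or
(\ref{short}).

Next we estimate what is left of $R_j$. Call a member of $R_j$
\emph{exceptional} if more than half of its ridges are low. By property 4
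the exceptional sets have norm $O(\eps/d)$. Let $S$ be any other active
set. For each $t$, the probability that the walk is accepted and $\sigma_t$
lies on $S$ with a tail which is not low is at least $1/(4N)$. These events
are disjoint, so a trial gives $S$ a useful arc with probability at least
$\ell/(4N)$.

Let $Y$ and $Y'$ be the numbers of non-exceptional active sets in a sphere
of allowance $A$ at the start and end of a block. The conditional expected
decreases during the block sum to at least $8Y'$, while the actual decrease
is at most $Y$. By (\ref{incr}) and the second inequality of Lemma
\ref{conc}, whp $Y'\leq Y/4+O(\eps A/\sqrt k)$. Using property 1, the sets
still active at the end of the phase have norm $O(\eps/d+\eps/\sqrt k)$.
These bounds sum to $O(\eps)$ over the $J$ phases, and $\|R_J\|=O(\eps)$.
So whp the members of $G$ with no useful arc are sparse.

We turn to the wasted arcs. Let $R'$ consist of the members of $R_{j+1}$
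which receive a useful arc in phase $j$. By (\ref{stat}), (\ref{incr}) and
Lemma \ref{conc}, whp
\[
\|R'\|=O(d^{-0.9}\|R_{j+1}\|\log d+\eps).
\]
A wasted arc falls into one of the following cases.
\begin{itemize}
\item Its set has weight $d^{-0.5}/n$.
\item Its set is in $R_{j+1}$ and has a useful arc from an earlier trial.
\item Its set is in $R_{j+1}$ and the preceding arc lies on the same set.
Given the arc, this has probability at most $2d^{-0.4}$, since every ridge
has total weight at least $d^{-0.5}/2$.
\item Its set is in $R_j$ and its tail is low.
\end{itemize}
The family of all $k$-sets has norm $O(k)$. So by (\ref{stat}), Lemma
\ref{sym}(b) and property 4, the conditional expected number of wasted arcs
which one trial puts in a test of allowance $A$ is at most
\[
O\Big(\frac{\ell A}N\Big)\Big(\frac{d^{-0.5}k}n+d^{-0.9}\|R'\|
+d^{-1.3}\|R_{j+1}\|+\frac\eps d\Big)
=O\Big(\frac{\ell A}N\,\eps d^{-0.3}\Big).
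\]
The sum over all trials of all phases is
$O(\eps A\sum_jd_j^{-0.3}\log d_j)=O(\eps A)$. Applying Lemma \ref{conc}
once to the whole process, with (\ref{incr}), shows that whp the wasted
arcs are thin.

Finally, link the last arc of each accepted walk to the first arc of the
next, and regard the new arcs as wasted. There are $O(N\ell^{-1}\log^2n)$
trials, and in each of them any given arc is first, or last, with
probability at most $1/(k!\,N)$. So the conditional expected numbers of
new arcs in a test $\Gamma$ sum to
\[
O(k\mu(\Gamma)N\ell^{-1}\log^2n)=O(\eps A(\Gamma)).
\]
By (\ref{short}) and Lemma \ref{conc} the new arcs are thin whp. We close
up the walk with $O(k)$ further wasted arcs, choosing their number so that
the length is congruent to $|G|$ modulo $k$. These are thin by
(\ref{short}), and we have the required walk $W$.

\step{4}{Correcting the error with signs}

Regard sets as square-free monomials in the letters, and a family as the
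sum of its members. We wish to write the error $E=G-\pi W$ in terms of
simple pieces.

A \emph{token} of order $r\in\{0,1,2\}$ is a product $\phi V$, where $V$ is
a $(k-r)$-set and the \emph{label} $\phi$ is respectively $\pm1$, $a-b$ or
$(a-a')(b-b')$. All the letters involved must be distinct. The traces of
the token are the sets obtained by adding to $V$ at most one letter from
each factor of the label. A family of tokens is sparse, or thin, if its
traces are. To \emph{move} a token of order $0$ or $1$ is to replace a
letter $x\in V$ by a letter $y$ not in the token. This changes $V$ to a set
$V'$ and leaves behind a token of the next order, since
\[
\phi V=\phi V'+\phi\,(x-y)(V\cap V').
\]

We will prove the following statement for $r\in\{0,1\}$.
\begin{quote}
$(*)$ Let $X$ be a sparse family of tokens of order $r$ in which the number
of tokens with each label is a multiple of $k$. Then $X=kY+X'$, where $Y$
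and $X'$ are families of tokens of orders $r$ and $r+1$, and both $kY$ and
$X'$ are sparse.
\end{quote}

Apply Lemma \ref{core}, with the letters of the labels as marks. Divide the
tokens with a given label and a given core $U$ into groups of size $k$ and
fewer than $k$ groups of size one. Each group chooses distinct letters
$z_1,\dots,z_p$, where $p=s-r$, uniformly from those which occur in none of
its tokens. At least $n/2$ letters are available. Move each member through
the sets $V_i\cup\{z_1,\dots,z_i\}$ for $0\leq i\leq p$. All the members
arrive at the same token, so a group of size $k$ gives a term of $kY$.
Every trace that appears is obtained from some $V_i$ or $V_i+a$ by adding
at most $s$ random letters, and a group produces $O(k)$ traces. By Lemmas
\ref{sym} and \ref{conc} these traces are sparse whp.

For each label, the number of groups of size one is a multiple of $k$.
Divide them in advance into batches of size $k$. Each batch chooses a
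uniformly random $(k-r)$-set $Z$ avoiding the letters of its label. Each
member, after making the moves above, continues to $\phi Z$ by a uniformly
random shortest sequence of moves. A batch thus gives another term of $kY$.

Each trace appearing on these longer journeys comes from the core by a
symmetric rule, conditioned on an event of probability $\Omega(1/n)$. (The
event is that $O(1)$ letters are avoided and, for a trace containing a
mark, that a final random letter equals that mark.) Each core has at most
$kn^2$ groups of size one, and each makes at most $k$ further moves. So the
expected number of these traces in a sphere of allowance $A$ is
$O(k^2n^3\|\U\|A)=O(\eps A)$. On a shortest sequence, sets which are $i$
moves apart differ in $i$ letters. Hence a batch contributes $O(k)$ traces
to a sphere of radius at most $1$, and it contributes $O(k^2)$ to any
sphere. By (\ref{allow}) its contribution is always $O(A/n)$. Lemma
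\ref{conc} now proves $(*)$.

By Step 3, $E$ is a sparse family of tokens of order $0$, and the numbers
with labels $1$ and $-1$ are congruent modulo $k$. After adding fewer than
$k$ pairs $S,-S$ we can apply $(*)$, obtaining $E=kY_0+X_1$.

Here we use the divisibility condition. Consider the linear map which sends
a set to its indicator vector in $\mathbb Z_k^n$. It sends the family of
all $k$-sets to zero. It does the same to the faces of any $K$, and to
$\pi W$, as each occurrence of a letter in a closed walk lies in $k$ arcs.
So it sends $E$, and hence $X_1$, to zero. In other words, for each letter
$a$, the labels of the form $a-b$ and those of the form $b-a$ occur in
$X_1$ equally often modulo $k$.

Fix a letter $o$. For each label $a-b$ not involving $o$, add fewer than
$k$ sums
\[
(a-b)V+(b-o)V+(o-a)V
\]
to make its frequency a multiple of $k$. Then do the same for each label
$a-o$ using sums $(a-o)V+(o-a)V$. All of these sums are zero. By the
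previous paragraph, the frequency of $o-a$ is now a multiple of $k$ too.
Choose the set $V$ in each added sum independently and uniformly, avoiding
the letters of its labels. The expected number of new traces in a sphere
$\Sigma$ of $m$-sets is $O(n^4|\Sigma|/\binom nm)$, so they are sparse whp.
A second application of $(*)$ gives
\[
E=kY_0+kY_1+X_2.
\]

We can make $X_2$ thin. For each of its tokens $\phi V$, choose distinct
random letters $z,z'\in V$ and distinct random letters $y,y'$ outside the
token, and substitute
\[
zz'=(z-y)(z'-y')+zy'+yz'-yy'.
\]
On expanding $\phi$ in the first term we obtain seven tokens of order $2$.
Each of their traces either is one of the four $k$-sets of $\phi V$, or
comes from a trace of $\phi V$ as in Lemma \ref{perturb}. So we may assume
that $X_2$ is thin.

We now return to arcs. For a token $(a-a')(b-b')V$ of $X_2$ and any
ordering $v$ of $V$, the \emph{square}
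\[
avb-a'vb-avb'+a'vb'
\]
is sent to zero by $\partial$ and to the token by $\pi$. The traces of its
arcs are traces of the token whatever $v$ is, and we leave $v$ undecided
for now.

Expand $kY_0+kY_1$ as a sum of terms $\pm kZ$, where the $k$-sets $Z$ have
norm $O(\eps/k)$. For each term choose a uniformly random ordering of $Z$.
Its $k$ rotations form a closed walk, which we call a \emph{loop}, and
$\pi$ sends the loop to $kZ$. List the loops and link the chosen ordering
of each to that of the next. By Lemma \ref{sym}(c), (\ref{short}) and Lemma
\ref{conc}, we can do this so that the arcs of the loops and links are
thin.

Let $\Phi$ be the sum of $W$, the squares, and the loops with their signs.
The links between loops are not included, and will serve only for joining.
Then $\partial\Phi=0$ and $\pi\Phi=G$. We keep $\Phi$ as a list of signed
arcs, without cancelling. For each $S\in G$ select a positive arc on $S$,
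taking the useful one if there is one, and let $P$ be the set of selected
arcs. The others can be paired so that
\begin{equation}\label{pairs}
\Phi=P+\sum(\tau-\sigma),\qquad\text{with }\pi\tau=\pi\sigma
\text{ in each pair.}
\end{equation}
None of the paired arcs is useful, so they are thin.

\step{5}{Planning the repairs}

Take a pair from (\ref{pairs}), say $\tau=a\dots b$ and
$\sigma=a'\dots b'$ on the set $S$. Choose distinct random letters
$x,y\in S\setminus\{a,b,a',b'\}$ and consider the six arcs
\begin{equation}\label{six}
\tau,\quad axy{*}b,\quad xab{*}y,\quad xa'b'{*}y,\quad a'xy{*}b',\quad\sigma,
\end{equation}
where each $*$ stands for the rest of $S$ in an order not yet decided.
Replace $\tau-\sigma$ by the sum of the five consecutive differences. In
the first, third and fifth of these pairs the two arcs have the same outer
letters, and we call them \emph{plain}. We call the other two
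\emph{crossed}. By Lemma \ref{perturb} we may assume that all the sets
$S\setminus I$, for $I\subseteq\{a,b,x,y\}$ or $I\subseteq\{a',b',x,y\}$,
form a thin multiset.

We also need a thin family $\T$ of ridges such that every $K$ contains one
of them. Choose each ridge independently with probability
$\min(1,\eps n/k^2)$. Whp every $K$ contains at least one and at most
$O(\eps n)$ chosen ridges, and they are sparse since
$M/\binom n{k-1}=\Theta(n/k^2)$.

We now use the undecided orders to bring everything close together. Make a
list of \emph{loose vertices}, consisting of the tails of the four middle
arcs in each sequence (\ref{six}), one tail from each square, and an
ordering of each member of $\T$. Each is a prefix of at most three letters
followed by a set $V$ whose order is undecided. Apply Lemma \ref{core} to
these sets $V$.

For each $U\in\U$ choose a uniformly random ordering $u$, and extend it by
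random letters to an arc $z_1\dots z_{s-1}uz_s$, its \emph{anchor}. List
the anchors and link each to the next. As $k\|\U\|=O(\eps)$, these links
are thin whp, just as for the loops. Add a link from an arc of $W$ to an
anchor, and another to a loop if there are any loops.

Order each $V$ by listing the letters deleted along its chain, in order of
deletion, followed by the ordering $u$ of its core. Add the tails of the
anchors to the list of loose vertices. Every loose vertex now has the form
$qu$, where $q$ has $s-1$ letters. Moreover, the final segments of length
at least $k-s$ of all the loose vertices, regarded as sets, form a thin
multiset. Indeed, those which contain all of $V$ have already been shown to
be thin. The shorter ones are sparse by Lemma \ref{core} and are not
ridges. For the anchors we use Lemma \ref{perturb}.

An \emph{exchange} is an ordered pair $(\tau,\sigma)$ of arcs on the same
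set. If this set is a face of $K\in\K$, we \emph{perform} the exchange by
choosing the short cycle on $K$ through $\sigma$ and then replacing
$\sigma$ by $\tau$. The result has one arc on each face of $K$, and
$\partial$ sends it to $\partial\tau-\partial\sigma$. The two ends of
$\tau$ are joined by $\tau$ itself, and the two ends of $\sigma$ are joined
by the rest of the cycle. So, for the purposes of connectivity, we may
treat both arcs as present. The \emph{trivial} exchange $(\sigma,\sigma)$
just makes the short cycle pass through $\sigma$.

Our pairs need not lie in distinct members of $\K$, or in any member. We
therefore replace them by \emph{gadgets}. A gadget is a list of $O(1)$
exchanges in which some letters are variables, and different gadgets have
different variables. There are three kinds.

(i) Let $(\tau,\sigma)$ be a plain or crossed pair, and let $B$ be the set
of outer letters of its two arcs. Take a variable $\bar c$ for each
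$c\in B$. For $I\subseteq B$, obtain $\tau_I$ and $\sigma_I$ by replacing
each $c\in I$ by $\bar c$. For each non-empty $I$, the gadget contains
$(\tau_I,\sigma_I)$ if $|I|$ is odd and $(\sigma_I,\tau_I)$ if $|I|$ is
even. The head of an arc does not involve its first letter and the tail
does not involve its last, so $\sum_I(-1)^{|I|}\partial\tau_I=0$, and
likewise for $\sigma$. Hence
\begin{equation}\label{box}
\sum_{I\neq\emptyset}(-1)^{|I|+1}(\partial\tau_I-\partial\sigma_I)
=\partial\tau-\partial\sigma.
\end{equation}

For a plain pair with $\tau=avb$, the arcs $av\bar b$, $\bar av\bar b$,
$\bar avb$ form a path, ignoring directions, between the ends of $\tau$.
The same holds for $\sigma$.

For a crossed pair with $\tau=axyvb$, the arcs $\tau_I$ with
$I\neq\emptyset$ form four connected pieces. Each contains one of the
vertices $x^*y^*vb$, where $x^*\in\{x,\bar x\}$ and $y^*\in\{y,\bar y\}$.
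Take two new variables $\xi,\eta$ and add trivial exchanges on the six arcs
$x^*y^*vb\xi$ and $y^*vb\xi\eta$. These join all four pieces to the head of
$\tau$. Do the same for $\sigma$ with two further variables.

(ii) For each arc $\tau$ of a link made in Step 4 or Step 5, take the
gadget of the plain pair $(\tau,\tau)$.

(iii) List the loose vertices with a given core. For each two consecutive
ones, $qu$ and $q'u$, take three words $\xi,\xi',\eta$ of $s-1$ variables
each. The gadget consists of the trivial exchanges on the arcs of the four
walks spelled by
\[
qu\xi,\qquad\eta u\xi,\qquad\eta u\xi',\qquad q'u\xi'.
\]
Together these walks join $qu$ to $q'u$.

In each gadget, every exchange involves a variable, and different exchanges
lie on different sets of letters and variables. Call the set of ordinary
letters of an exchange its \emph{base}. Each base is one of the sets
$S\setminus I$ above, a trace of an arc of a link, or a final segment of a
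loose vertex, and each of these is used $O(1)$ times. So the bases form a
thin multiset. We fix guards for it.

\step{6}{Making the repairs and joining all of the cycles}

Call a choice of values for the variables of one gadget \emph{valid} if
\begin{itemize}
\item the values differ from each other and from the letters of the gadget,
\item the exchanges lie on faces of distinct members of $\K$,
\item whenever a base is a ridge, the member of $\K$ used by its exchange
does not contain its guard.
\end{itemize}
Independent uniform values are valid with probability $1-O(\eps)$. Indeed,
the first condition fails with probability $O(k/n)$. By (\ref{deg}), a
given exchange lies on a member of $G$ with probability at most $2\eps$. If
two exchanges use the same member of $\K$ then the union of their sets has
sum $0$ modulo $n$, and this has probability at most $1/n$ because the
union involves a variable. Finally, a guard lies in at most one member of
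$\K$, which rules out at most two values of one variable.

Give each gadget a uniformly random valid choice, independently. Fix
$K\in\K$. An exchange whose base has size $k-j$ can use $K$ only if the
base is inside $K$, and then does so with probability $O(n^{-j})$. For
$j\geq2$ there are $O(\eps n^j)$ such bases, by (\ref{allow}). For $j=1$ we
need only count the bases whose guards are not inside $K$, and there are
$O(\eps n)$ of these. So the expected number of gadgets using $K$ is
$O(\eps)$.

For each two gadgets consider the event that they use a common member of
$\K$. As a gadget uses $O(1)$ members, the probabilities of the events
involving a given gadget sum to $O(\eps)$. The local lemma applies with
$x_B=2\Pr(B)$. We can therefore choose the values so that all the exchanges
use distinct members of $\K$.

Perform all of the exchanges. Each unused $K\in\K$ contains a member of
$\T$, and we choose the short cycle on $K$ to pass through the
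corresponding loose vertex. Let $D^*$ consist of all the resulting arcs
together with $P$.

There is exactly one arc of $D^*$ on each $k$-set, since $P$ accounts for
$G$ and the other arcs account for the faces of members of $\K$. By
(\ref{box}) and (\ref{pairs}),
\[
\partial D^*=\partial P+\sum(\partial\tau-\partial\sigma)=\partial\Phi=0.
\]

It remains to check that $D^*$ is connected. Every arc of $W$, of a loop,
of a square or of a link either is in $P$ or belongs to a plain pair. So
its two ends are in the same weak component of $D^*$. The links now show
that $W$, the loops and the anchors have all their vertices in one
component. By the gadgets of kind (iii), this component contains every
loose vertex. It therefore contains the vertices of every square and the
ends of every arc in (\ref{six}). We saw that the arcs of each gadget are
joined to vertices of these types, so the component contains all the short
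cycles on which an exchange was performed, together with the new arcs.
Every other short cycle passes through a loose vertex.

Thus $D^*$ is connected, and an Euler tour of it spells a ucycle for the
$k$-subsets of $[n]$.
\end{proof}

\section{Packings and Coverings}

When $n$ does not divide $\binom nk$ we can ask how close a cyclic word can
come to being a ucycle. Call a cyclic word over $[n]$ a \emph{packing} if
its intervals of length $k$ give distinct $k$-subsets, and a
\emph{covering} if every $k$-subset is given by at least one of them. Let
$p(n,k)$ be the greatest length of a packing and $c(n,k)$ the least length
of a covering. Asymptotic estimates are given in \cite{B,CHHM,DL}. A small
change to the construction determines both numbers exactly.

\begin{theorem}
There is an absolute constant $C$ such that, if $k\geq C$ and $n\geq Ck$,
then
\[
p(n,k)=n\left\lfloor\frac1n\binom nk\right\rfloor
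\qquad\text{and}\qquad
c(n,k)=n\left\lceil\frac1n\binom nk\right\rceil.
\]
\end{theorem}

\begin{proof}
Each letter lies in $kN/n$ of the $k$-subsets, and each of its occurrences
lies in $k$ intervals. So it occurs at most $\lfloor N/n\rfloor$ times in a
packing and at least $\lceil N/n\rceil$ times in a covering. This shows
that neither value can be improved.

Let $L$ be one of the two values and let $g=\gcd(n,k)$. Since $n$ divides
both $kL$ and $kN$, we have $|L-N|=qn/g$ for some integer $0\leq q<g$. Let
$H$ be the family of intervals of $k$ consecutive residues modulo $n$ whose
first element is congruent to one of $1,\dots,q$ modulo $g$. Then
$|H|=|L-N|$, and every letter lies in the same number of members of $H$.
Remove $H$ from the family of all $k$-sets in the case of a packing, and
add a second copy of $H$ in the case of a covering. In the resulting
multiset each letter lies in $kL/n$ sets, which is a multiple of $k$.

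Only $O(1)$ members of $H$ have $O(1)$ letters outside any given $K$, and
$|H|<n$. By (\ref{allow}), any choice of one arc on each member of $H$ is
therefore thin. For a packing, discard also in Step 1 the members of $\K$
which have a face in $H$, so that $H\subseteq G$. This changes each count
in (\ref{deg}) by $O(1)$, for which there is room in the Chernoff estimate.

Now take the target to be $G-H$ for a packing and $G+H$ for a covering. At
the end of Step 3, make the length of $W$ congruent to $|G|\pm|H|$ modulo
$k$. In Step 4 put $E=G\pm H-\pi W$. This is still sparse, and its image in
$\mathbb Z_k^n$ is still zero. Let $P$ contain one arc for each member of
the target, counted with multiplicity. Any useful arcs left out of $P$ lie
on members of $H$, so the paired arcs are still thin. Steps 5 and 6 apply
unchanged and give a packing or covering of length $L$.
\end{proof}

We have made no attempt to keep $C$ small, and the proof gives a very large
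value. It says nothing about the range $k+3\leq n<Ck$, and we do not know
whether the divisibility condition is sufficient there too.

\end{document}
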